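\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\tr}{Tr}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\Cell}{\mathcal C}
\newcommand{\Risk}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}{\frac1n\sum_{i=1}^n}

\title{Concentration of Measure and Local Gaussian Equivalence\\
with an application to Non-Convex Learning}
\author{Claude}
\date{Autonomous unpublished manuscript}

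\begin{document}
\maketitle

\begin{abstract}
Concentrated random vectors behave like Gaussian vectors in spectral problems. In non-linear learning problems they need not, and the known universality theorems for non-convex risks assume that the relevant projections of the data are Gaussian. We remove this assumption. Under the weak concentration of quadratic forms that underlies the Mar\v{c}enko--Pastur theorem, we prove that the parameter space is covered by $e^{o(n)}$ convex cells, on each of which the projections of the data are asymptotically one fixed non-Gaussian vector plus an independent Gaussian process. This reduces to Gaussian problems the minimum of a non-convex empirical risk under arbitrary bounded constraints, and the trajectories of gradient descent and of general first-order methods. It also extends Gordon's inequality, with its sharp constant, to all such data.
\end{abstract}

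\tableofcontents

\section*{Nomenclature}

\begin{tabular}{lp{0.78\textwidth}}
$\M_{p,k}$ & Real matrices of size $p\times k$.\\
$\|\cdot\|,\ \|\cdot\|_F$ & Euclidean or spectral norm; Frobenius norm.\\
$\B_R$ & Closed centered ball of radius $R$ (Frobenius ball in $\M_{p,k}$).\\
$[s]_K$ & The real number $s$ clipped to $[-K,K]$.\\
$W_\gamma$ & Wasserstein distance of order $\gamma$.\\
$\imath$ & Imaginary unit.\\
$C,\ C_\delta$ & Constants, that is, quantities independent of $n$. They may change from line to line, and only $C_\delta$ may depend on $\delta$.\\
$o_{\PP}(1)$ & A random variable tending to $0$ in probability.
\end{tabular}

\medskip\noindent
Unless it is called constant or fixed, every object may depend on $n$, and limits are taken as $n\to\infty$. Our statements concern arbitrary sequences of objects. They are therefore uniform in these objects, as one sees by selecting a worst case for each $n$.

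\section*{Introduction}

Let $X=(x_1,\ldots,x_n)\in\M_{p,n}$ have independent columns, with $p=O(n)$. Louart and Couillet \cite{LC18} proposed to model the $x_i$ as concentrated vectors, whose entries may depend on one another in a complicated way. They showed that the resolvent of $XX^T/n$ then has the same deterministic equivalent as for Gaussian data. Their goal was the analysis of learning algorithms on realistic data, such as the outputs of generative networks \cite{SLTC20}. The spectral part of this program is now far advanced. Concentration of the quadratic forms $x_i^TAx_i$ is the condition behind the Mar\v{c}enko--Pastur law \cite{BZ08,Yas16}, and its quantitative versions give local laws \cite{FMPW26,MM26} and Tracy--Widom fluctuations \cite{CL26}.

Most learning methods are not spectral. They minimize, or run a descent algorithm on, an empirical risk
\begin{equation}\label{eq:risk}
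L(\Theta)=\avg\ell(\Theta^Tx_i)+r(\Theta),\qquad \Theta\in S\subset\M_{p,k},
\end{equation}
where the loss $\ell$, the regularizer $r$ and the set $S$ are often non-convex. Here the data cannot simply be replaced by Gaussian vectors. If $x_i$ is uniform on $\{-1,1\}^p$, for instance, the \emph{score} $\theta^Tx_i$ is far from Gaussian when $\theta$ is sparse, and the minimizer may well be sparse.

Earlier work meets this difficulty in two ways. The first is to exclude the non-Gaussian directions. After the work of Hu and Lu \cite{HL23} on strongly convex random feature models, Montanari and Saeed \cite{MS22} proved universality of the minimum of \eqref{eq:risk} without convexity, when the parameters lie in a ``domain of Gaussianity''.\footnote{This is a symmetric convex set on which all scores are asymptotically Gaussian. The data are subgaussian. The domain has to be found for each data model, and one has to show that it contains a minimizer.} The second is to keep a low-dimensional non-Gaussian component. This has been done for convex problems: for linear factor mixtures in \cite{ML25}, for random features in the quadratic regime in \cite{WHL25}, and for concentrated data in \cite{YLTL26}.\footnote{The formulas of \cite{YLTL26} rest on a conjectured non-Gaussian form of the convex Gaussian min--max theorem. See also \cite{ZLTL26} on general convex regularizers. The description of a score as a fixed projection plus an independent Gaussian variable comes from this line of work.} As for algorithms, universality is known for matrices with independent entries \cite{BLM15,Han25,LWF25}, for matrices with sign or permutation symmetries \cite{DLS23,WZF24}, and for specific designs such as rank-one quadratic sensing \cite{NLS26}.

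To our knowledge, no existing result describes a non-convex minimum, or the trajectory of a non-linear algorithm, for general concentrated data. This is the purpose of the present article. We show that the hypothesis of the Mar\v{c}enko--Pastur theorem already forces the non-Gaussian directions to be so few that they can be treated one at a time. The contributions are the following.
\begin{enumerate}
\item A structure theorem for random vectors with concentrated quadratic forms (Theorems~\ref{th:structure} and~\ref{th:cover}). Every bounded set of parameters is covered by $e^{o(n)}$ convex cells. In the cell with center $M$, the scores $\Theta^Tx_i$ behave jointly like
\[
M^Tx_i+(\Theta-M)^Tg_i,\qquad g_i\sim\mathcal N(0,\E[x_ix_i^T])\ \text{ independent of }x_i.
\]
\item A Gaussian equivalent for the minimum of \eqref{eq:risk} (Theorem~\ref{th:global}). It requires no convexity, no delocalization and no Gaussianity of the scores. The samples need not be identically distributed, and labels may depend on the features in any way.
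\item Gordon's inequality, with its sharp constant, for arbitrary bounded sets and non-convex losses (Theorem~\ref{th:gordon}). It holds in particular for all isotropic log-concave data.
\item A Gaussian equivalent for first-order methods with non-separable Lipschitz updates, such as gradient descent and approximate message passing (Theorem~\ref{th:dynamics}). Concentration of quadratic forms is also necessary for this result (Proposition~\ref{pr:necessity}).
\end{enumerate}
These results are asymptotic, and we give no rates. We assume means of bounded norm, whereas \cite{LC18} allows a common mean of norm $O(\sqrt p)$. The Gaussian problems that we arrive at can themselves be hard, as they include spin glass models.

Section~\ref{sec:structure} proves the structure theorem. Section~\ref{sec:erm} applies it to minima and Section~\ref{sec:dynamics} to algorithms. Two truncation arguments are left to the appendix.

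\section*{Preamble}

\begin{remark}[Labels]\label{rem:labels}
There are no labels in \eqref{eq:risk} because we regard them as extra coordinates of $x_i$. They are read by columns of $\Theta$ that the constraint $\Theta\in S$ keeps equal to the corresponding basis vectors. Appending a fixed number of coordinates with bounded second moments changes a quadratic form $x^TAx$, $\|A\|\le1$, by $O(1)$ in $L^1$. Definition~\ref{def:qc} below is thus unaffected, whatever the dependence between labels and features.
\end{remark}

Let us outline the argument. A vector $x$ with $\Sigma=\E[xx^T]$ is a centered Gaussian vector exactly when the map
\[
D(\theta)=\E\big[(x-\imath\Sigma\theta)\,e^{\imath\theta^Tx}\big]\in\mathbb C^p
\]
vanishes. In a direction almost orthogonal to the values of $D$, the projection of $x$ is almost Gaussian. It is classical that \emph{most} projections of a high-dimensional vector are Gaussian \cite{DF84}. This does not suffice, since a minimizer is selected among exponentially many directions. We need to show that $D$ takes, to any fixed precision, only $e^{o(n)}$ values on a ball.

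The reason is that $D(\theta)$ can be recovered from $\theta+u$, where $u\sim\mathcal N(0,\tau^2I_p/n)$, \emph{however large the constant $\tau$}. Such a noisy observation carries only $O(n/\tau^2)$ bits about $\theta$, and the count follows. The minimum of $L$ over one cell concentrates at an exponential rate, so the $e^{o(n)}$ cells can be studied separately. Finally, a trajectory of an algorithm nearly minimizes a suitable non-convex risk, so algorithms fall under the same theory.

Besides standard inequalities (Gaussian Poincar\'e and concentration, McDiarmid, symmetrization and contraction), we use the following result, and only for Theorem~\ref{th:gordon}.

\begin{theorem}[Gordon \cite{Gor88}, in the form of \cite{TOH15,MM21}]\label{th:classical}
Let $\mathcal D\subset\R^p\times\R^q$ and $\mathcal A\subset\R^n$ be compact, and let $\Psi$ be continuous on $\mathcal D\times\mathcal A$. Let $G\in\M_{p,n}$, $g\in\R^p$ and $h\in\R^n$ have independent $\mathcal N(0,1)$ entries. Then, for all $t\in\R$,
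\[
\PP\Big(\min_{(v,w)\in\mathcal D}\max_{\alpha\in\mathcal A}\{v^TG\alpha+\Psi\}<t\Big)
\le2\,\PP\Big(\min_{(v,w)\in\mathcal D}\max_{\alpha\in\mathcal A}\{\|v\|h^T\alpha+\|\alpha\|g^Tv+\Psi\}\le t\Big).
\]
\end{theorem}

\section{Gaussian defect of a concentrated random vector}\label{sec:structure}

\subsection{Definitions and first properties}

Throughout the article, $p=O(n)$.

\begin{definition}[Quadratic concentration]\label{def:qc}
A random vector $x\in\R^p$ with $\Sigma=\E[xx^T]$ is \emph{quadratically concentrated} if $\|\Sigma\|=O(1)$ and
\[
\kappa:=\frac1n\sup_{\|A\|\le1}\E\big|x^TAx-\tr(A\Sigma)\big|\longrightarrow0 .
\]
It satisfies \emph{condition (U)} if the variables $(v^Tx)^2$, $\|v\|\le1$, are uniformly integrable as $v$ and $n$ vary.
\end{definition}

\begin{example}\label{ex:data}
It suffices to test symmetric matrices with $0\le A\le I_p$. For these, the Cauchy--Schwarz inequality gives
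\[
\E|x^TAx-\tr(A\Sigma)|\le C\big(n\operatorname{Var}\|A^{1/2}x\|\big)^{1/2}.
\]
The following vectors are quadratically concentrated.
\begin{itemize}
\item The convexly $q$-exponentially concentrated vectors of \cite{LC18}, with bounded observable diameter and bounded mean. The variance above is then $O(1)$. This class contains the $O(1)$-Lipschitz images of standard Gaussian vectors with bounded mean.
\item Isotropic log-concave vectors, for which the variance is $O(\log p)$ \cite{Kla23}.
\item Vectors with independent standardized entries and bounded fourth moments, and the tensor features of fixed degree built from such entries \cite{BVZ21}.
\end{itemize}
The first two classes satisfy (U), since their projections have bounded fourth moments.
\end{example}

Until the end of Subsection~\ref{sse:size}, $x$ is quadratically concentrated and $\varphi(\theta)=\E e^{\imath\theta^Tx}$. For any complex random variable $Y$ we have
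\begin{equation}\label{eq:bessel}
\|\E[xY]\|\le\|\Sigma\|^{1/2}(\E|Y|^2)^{1/2}.
\end{equation}
In particular, the map $D$ of the preamble satisfies $\|D(\theta)\|\le C(1+\|\theta\|)$.

\begin{definition}[Gaussian defect]\label{def:defect}
The \emph{Gaussian defect} of $x$ is the seminorm
\[
N(v)=\sup_{\theta\in\R^p}\frac{|v^TD(\theta)|}{1+\|\theta\|^2}\le C\|v\|.
\]
For $\Theta,M\in\M_{p,k}$ with columns $\theta_a,m_a$, we set
\[
d^x_M(\Theta)=\sum_{a=1}^kN(\theta_a-m_a)+\sum_{a,b=1}^k\big|(\theta_a-m_a)^T\Sigma m_b\big|.
\]
\end{definition}

Both quantities depend only on the law of $x$. If $x$ has independent standardized entries with bounded third moments, a Taylor expansion gives $|D_j(\theta)|\le C\theta_j^2$, so that $N(v)\le C\|v\|_\infty$. Smallness of $N$ is thus an intrinsic form of delocalization. The next lemma uses the characteristic function version of Stein's method \cite{Tik80}.

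\begin{lemma}\label{lem:stein}
Fix $k$, $R$, $\eta>0$ and a bounded continuous function $F$ on $\R^k$. Let $g\sim\mathcal N(0,\Sigma)$ be independent of $x$. For all $\Theta,M\in\B_R$ and $t\in\R^k$,
\begin{align}
\Big|\varphi(\Theta t)-\varphi(Mt)\,e^{-\frac12\|\Sigma^{1/2}(\Theta-M)t\|^2}\Big|&\le C_t\,d^x_M(\Theta),\label{eq:cf}\\
\big|\E F(\Theta^Tx)-\E F\big(M^Tx+(\Theta-M)^Tg\big)\big|&\le\eta+C_{\eta,F}\,d^x_M(\Theta).\label{eq:weak}
\end{align}
\end{lemma}

\begin{proof}
Put $m=Mt$, $v=(\Theta-M)t$ and $h(s)=\varphi(m+sv)$. Since $\nabla\varphi(\theta)=\imath D(\theta)-\Sigma\theta\varphi(\theta)$,
\[
h'(s)+s\,(v^T\Sigma v)\,h(s)=\imath\,v^TD(m+sv)-(v^T\Sigma m)\,h(s).
\]
On $[0,1]$ the right side has modulus at most $C_td^x_M(\Theta)$. Solving this linear equation gives \eqref{eq:cf}, and hence \eqref{eq:weak} for trigonometric polynomials.

The two vectors in \eqref{eq:weak} have bounded second moments, so they leave a large fixed cube with arbitrarily small probability. By Fej\'er's theorem, $F$ is approximated uniformly on this cube by trigonometric polynomials that are bounded everywhere by $\sup|F|$. This proves \eqref{eq:weak}.
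\end{proof}

\subsection{Size of the defect}\label{sse:size}

We start with the Gaussian shift argument behind the dual Sudakov inequality \cite[Section~3.3]{LT91}. Lata{\l}a \cite{Lat06} applied it to polynomial maps; we will apply it to $D$.

\begin{lemma}\label{lem:shift}
Let $u\sim\mathcal N(0,\sigma^2I)$ in a Euclidean space and let $\theta_1,\ldots,\theta_J\in\B_R$. If there are disjoint Borel sets $A_j$ with $\PP(\theta_j+u\in A_j)\ge\frac12$ for all $j$, then $J\le4e^{R^2/\sigma^2}$.
\end{lemma}

\begin{proof}
The density of the law of $\theta_j+u$ with respect to that of $u$ has second moment $e^{\|\theta_j\|^2/\sigma^2}$. By Cauchy--Schwarz, $\frac14\le e^{R^2/\sigma^2}\PP(u\in A_j)$. Now sum over $j$.
\end{proof}

The hypothesis $\kappa\to0$ enters our theory only through the following proposition.

\begin{proposition}[Stability under large noise]\label{pr:stability}
Fix $R,\tau>0$. Let $u\sim\mathcal N(0,\tau^2I_p/n)$ and $\Gamma_0=\exp(-\tau^2\tr\Sigma/2n)$. Then
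\[
\sup_{\|\theta\|\le R}\E\big\|D(\theta+u)-\Gamma_0D(\theta)\big\|^2\longrightarrow0.
\]
\end{proposition}

\begin{proof}
We first bound the variance. The Jacobian matrix of $D$ is
\[
\nabla D(\theta)=\imath\,\E\big[(xx^T-\Sigma)e^{\imath\theta^Tx}\big]+\Sigma\theta\,\E\big[x^Te^{\imath\theta^Tx}\big].
\]
Let $Y$ be real with $|Y|\le1$. The matrix $H=\E[(xx^T-\Sigma)Y]$ has spectral norm at most $2\|\Sigma\|$ and nuclear norm $\sup_{\|A\|\le1}\tr(AH)\le n\kappa$. Hence $\|H\|_F^2\le2\|\Sigma\|n\kappa$. Taking $Y=\cos\theta^Tx$ and $Y=\sin\theta^Tx$, and using \eqref{eq:bessel}, we get $\|\nabla D(\theta)\|_F^2\le C(n\kappa+\|\theta\|^2)$ on all of $\R^p$. The Gaussian Poincar\'e inequality yields
\[
\E\|D(\theta+u)-\E D(\theta+u)\|^2\le\frac{C\tau^2}n\Big(n\kappa+R^2+\frac{\tau^2p}n\Big)\longrightarrow0.
\]

For the mean, let $\Gamma(x)=\exp(-\tau^2\|x\|^2/2n)$. Integrating first over $u$ gives
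\[
\E D(\theta+u)=\E\Big[\Big(x-\imath\Sigma\theta+\frac{\tau^2}n\Sigma x\Big)\Gamma(x)e^{\imath\theta^Tx}\Big].
\]
Now $\E|\Gamma(x)-\Gamma_0|^2\le\E|\Gamma(x)-\Gamma_0|\le\tau^2\kappa/2$. By \eqref{eq:bessel},
\[
\|\E D(\theta+u)-\Gamma_0D(\theta)\|\le C(1+R)\tau\sqrt\kappa+C\tau^2/n\longrightarrow0.\qedhere
\]
\end{proof}

\begin{theorem}[Structure of the non-Gaussian directions]\label{th:structure}
Let $x$ be quadratically concentrated and fix $\eps>0$. There is a set $\mathcal W\subset\R^p$ of $e^{o(n)}$ vectors, of norm at most $C_\eps$, such that
\[
N(v)\le\max_{w\in\mathcal W}|w^Tv|+\eps\|v\|\qquad\text{for all }v\in\R^p.
\]
\end{theorem}

\begin{proof}
Choose a constant $R$ such that $\|D(\theta)\|\le\eps(1+\|\theta\|^2)$ outside $\B_R$. Let $\theta_1,\ldots,\theta_J$ be a maximal family in $\B_R$ whose images under $D$ are at mutual distances larger than $\eps$. The vectors $2\operatorname{Re}D(\theta_j)$ and $2\operatorname{Im}D(\theta_j)$ form a set $\mathcal W$ satisfying the stated inequality. It remains to bound $J$.

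Fix $\tau$, and note that $\Gamma_0$ is bounded away from $0$. The sets
\[
A_j=\{\theta\in\R^p:\ \|D(\theta)-\Gamma_0D(\theta_j)\|\le\Gamma_0\eps/2\}
\]
are disjoint. By Proposition~\ref{pr:stability}, $\PP(\theta_j+u\in A_j)\ge\frac12$ for all $j$ when $n$ is large. Lemma~\ref{lem:shift} gives $\limsup\frac1n\log J\le R^2/\tau^2$. Since $J$ does not depend on $\tau$, we conclude that $\log J=o(n)$.
\end{proof}

\subsection{Covering by Gaussian cells}

Let now $x_1,\ldots,x_n$ be quadratically concentrated, uniformly in $i$, with second moment matrices $\Sigma_i$ and defects $N_i$.

\begin{definition}[Cells]
The \emph{cell} with center $M\in\M_{p,k}$ and radius $\eps$ is the closed convex set
\[
\Cell_M(\eps)=\{\Theta\in\M_{p,k}:\ d_M(\Theta)\le\eps\},\qquad\text{where } d_M=\avg d^{x_i}_M.
\]
\end{definition}

The terms $(\theta_a-m_a)^T\Sigma_im_b$ in $d_M$ force us to choose the centers carefully. We use an elementary energy--entropy argument, related to the decompositions of \cite{Eld20}.

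\begin{lemma}\label{lem:center}
Let $E$ be a non-empty finite subset of a Euclidean ball $\B_R$, and let $\delta>0$. There is a subset $A\subset E$ with $\#A\ge e^{-R^2/\delta^2}\#E$ whose barycenter $m_A$ satisfies
\[
\frac1{\#A}\sum_{\theta\in A}|\langle w,\theta-m_A\rangle|\le\delta\|w\|\qquad\text{for all }w.
\]
\end{lemma}

\begin{proof}
Let $A$ maximize $\|m_A\|^2+\delta^2\log\#A$. Comparing with $E$ gives the bound on $\#A$. Given $w$, split $A$ into $A_1$ and $A_2$, of proportions $q_1$ and $q_2$, according to whether $\langle w,\theta-m_A\rangle>0$. If one part is empty, all these scalar products vanish. Otherwise, by maximality,
\[
\sum_jq_j\|m_{A_j}-m_A\|^2=\sum_jq_j\big(\|m_{A_j}\|^2-\|m_A\|^2\big)\le\delta^2\sum_jq_j\log\frac1{q_j}\le\delta^2.
\]
The average in the statement equals $\sum_jq_j|\langle w,m_{A_j}-m_A\rangle|$, which is at most $\delta\|w\|$.
\end{proof}

\begin{theorem}[Covering theorem]\label{th:cover}
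Fix $k$ and $R$. There are sequences $\eps_n\to0$ and $J_n=e^{o(n)}$ such that every $S\subset\B_R\subset\M_{p,k}$ is covered by at most $J_n$ cells $\Cell_M(\eps_n)$, with centers in the convex hull of $S$.
\end{theorem}

\begin{proof}
By a diagonal argument, it suffices to treat a fixed radius $C\delta$ for every $\delta>0$. Let $\mathcal W_i$ be given by Theorem~\ref{th:structure} for $x_i$ with precision $\delta$. For $V=(v_1,\ldots,v_k)$ consider the seminorm
\[
N'(V)=\avg\sum_{a=1}^k\max_{w\in\mathcal W_i}|w^Tv_a|.
\]
If $U\in\M_{p,k}$ has independent $\mathcal N(0,\tau^2/n)$ entries, then
\[
\E N'(U)\le C_\delta\,\tau\max_i\sqrt{\log(2\#\mathcal W_i)/n}\longrightarrow0.
\]
Take a maximal family $(\Theta_j)$ in $S$ with mutual $N'$-distances larger than $\delta$. The sets $\{\Theta:N'(\Theta-\Theta_j)\le\delta/2\}$ are disjoint. By Lemma~\ref{lem:shift}, the family has at most $4e^{nR^2/\tau^2}$ elements for large $n$. As $\tau$ is arbitrary, $S$ is a union of $e^{o(n)}$ pieces of $N'$-diameter at most $2\delta$, uniformly in $S$.

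In one piece, choose a $\delta$-net $E$ for the Frobenius norm with $\log\#E\le C_\delta n$. Lemma~\ref{lem:center} provides $A\subset E$ with barycenter $M$. By convexity, $N'(\Theta-M)\le2\delta$ on $A$. The first part of $d_M$ is thus at most $C\delta$ on $A$. By the lemma, each term $|(\theta_a-m_a)^T\Sigma_im_b|$ has average at most $C\delta$ over $A$. So $d_M$ has average at most $C\delta$ over $A$, and half of the points of $A$ lie in $\Cell_M(2C\delta)$.

Remove these points from $E$ and repeat. Each round removes a proportion at least $\frac12e^{-R^2/\delta^2}$ of the remaining points, so $E$ is exhausted after $O(n)$ rounds. Since $d_M$ is $C$-Lipschitz, enlarging the radii by $C\delta$ covers the whole piece. In total we have used $O(n)e^{o(n)}=e^{o(n)}$ cells.
\end{proof}

\section{Minimum of a non-convex empirical risk}\label{sec:erm}

\subsection{Setup and notations}

\begin{assumption}[Data]\label{as:data}
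The vectors $x_1,\ldots,x_n$ are independent and quadratically concentrated, uniformly in $i$.
\end{assumption}

\begin{assumption}[Risk]\label{as:risk}
The integer $k$, the radius $R$ and the loss $\ell:\R^k\to\R_+$ are fixed. The set $S\subset\B_R$ is non-empty and compact, and $r:S\to\R$ is continuous. For some $\gamma\in\{1,2\}$ the function $\ell^{1/\gamma}$ is Lipschitz. If $\gamma=2$, the $x_i$ satisfy (U), uniformly in $i$.
\end{assumption}

No regularity uniform in $n$ is asked of $S$ or $r$. Let $g_i\sim\mathcal N(0,\Sigma_i)$ be independent of each other and of $X$, and let $G=(g_1,\ldots,g_n)$. With the risk \eqref{eq:risk} and a center $M$ we associate the \emph{local Gaussian risk}
\[
L_M(\Theta)=\avg\ell\big(M^Tx_i+(\Theta-M)^Tg_i\big)+r(\Theta).
\]
In $L_M$ the parameter interacts only with the Gaussian matrix $G$. The data enter through the $k$-dimensional vectors $M^Tx_i$, which act as an independent external field.

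The following lemma, proved in Appendix~\ref{app:loss}, lets us work with bounded Lipschitz losses.

\begin{lemma}\label{lem:truncation}
Let $S'\subset S$ be non-empty and compact, and let $M\in\B_R$. Replacing $\ell$ by the Lipschitz function $\min(\ell,K)$ lowers $\min_{S'}L$ and $\min_{S'}L_M$ by amounts whose expectations tend to $0$ as $K\to\infty$, uniformly in $n$, $M$ and $S'$.
\end{lemma}

\subsection{A first equivalent, on a single cell}

The smoothing of the minimum and the polynomial approximation in the next proof are borrowed from \cite{MS22}.

\begin{proposition}\label{pr:local}
Under Assumptions~\ref{as:data} and~\ref{as:risk}, let $M\in\B_R$ and let $S'\subset S$ be non-empty and compact, with $\sup_{S'}d_M\to0$. Then both $\min_{S'}L$ and $\min_{S'}L_M$ differ from $\E\min_{S'}L_M$ by $o(1)$ in $L^1$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:truncation}, we may take $\ell$ Lipschitz with values in $[0,K]$. Changing one sample then changes each minimum by at most $K/n$. Both minima have variance $O(1/n)$, and only their expectations need to be compared.

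\emph{Discretization.} With independent uniform signs $\epsilon_i$, symmetrization and contraction give
\begin{equation}\label{eq:l1}
\E\sup_{\|v\|\le1}\avg|v^Tx_i|\le\max_i\|\Sigma_i\|^{1/2}+\frac2n\,\E\Big\|\sum_i\epsilon_ix_i\Big\|\le C.
\end{equation}
The same holds for the $g_i$. Cover $S'$ by $e^{C_\delta n}$ compact subsets of diameter at most $\delta$, and select a minimizer of $r$ in each. By \eqref{eq:l1}, restricting to the resulting finite set $E$ changes the expected minima by at most $C\delta$.

\emph{Smoothing.} For functions $h_i:E\to[0,K]$, the quantity
\[
\Phi=-\frac1{\beta n}\log\sum_{\Theta\in E}\exp\Big(-\beta\sum_{i=1}^nh_i(\Theta)-\beta nr(\Theta)\Big)
\]
is within $C_\delta/\beta$ of $\min_E(\frac1n\sum_ih_i+r)$. It therefore suffices, for fixed $\delta$ and $\beta$, to compare $\E\Phi$ for the two choices
\[
\ell_i(\Theta)=\ell(\Theta^Tx_i)\qquad\text{and}\qquad\tilde\ell_i(\Theta)=\ell\big(M^Tx_i+(\Theta-M)^Tg_i\big).
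\]

\emph{Interpolation.} Independently for each $i$, take $h_i=\ell_i$ with probability $t$ and $h_i=\tilde\ell_i$ otherwise. Write $\langle\cdot\rangle$ for the Gibbs average on $E$ defined by the sum in $\Phi$. Write $\langle\cdot\rangle_i$ for the same average with $h_i$ omitted; it is independent of $(x_i,g_i)$. Then
\[
\frac d{dt}\E\Phi=-\frac1{\beta n}\sum_{i=1}^n\Delta_i,\qquad
\Delta_i=\E\log\langle e^{-\beta\ell_i}\rangle_i-\E\log\langle e^{-\beta\tilde\ell_i}\rangle_i.
\]
Given $\eta>0$, approximate the logarithm on $[e^{-\beta K},1]$ within $\eta$ by a polynomial. The power $\langle e^{-\beta\ell_i}\rangle_i^q$ is the average of $\prod_{l\le q}e^{-\beta\ell_i(\Theta_l)}$ over independent draws $\Theta_1,\ldots,\Theta_q$ from $\langle\cdot\rangle_i$. For fixed draws, integrate over $(x_i,g_i)$ and apply \eqref{eq:weak} to $(\Theta_1,\ldots,\Theta_q)\in\M_{p,qk}$ with center $(M,\ldots,M)$. We have
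\[
d^{x_i}_{(M,\ldots,M)}(\Theta_1,\ldots,\Theta_q)\le q\sum_{l\le q}d^{x_i}_M(\Theta_l).
\]
Taking the precision in \eqref{eq:weak} small compared with the coefficients of the polynomial, we obtain
\[
|\Delta_i|\le3\eta+C_\eta\,\E\langle d^{x_i}_M\rangle_i\le3\eta+C_\eta e^{\beta K}\,\E\langle d^{x_i}_M\rangle.
\]
The last Gibbs average does not depend on $i$. Hence $\frac1n\sum_i|\Delta_i|\le3\eta+C_\eta e^{\beta K}\sup_{S'}d_M$ for all $t\in[0,1]$. Let $n\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{The global equivalent}

\begin{theorem}[Local Gaussian equivalence]\label{th:global}
Under Assumptions~\ref{as:data} and~\ref{as:risk}, let $\eps_n$ be given by Theorem~\ref{th:cover}, or be any larger sequence tending to $0$. With the convention $\min\emptyset=+\infty$,
\[
\min_{\Theta\in S}L(\Theta)\;-\;\inf_{M\in\B_R}\ \E\min_{\Theta\in S\cap\Cell_M(\eps_n)}L_M(\Theta)\ \longrightarrow\ 0\qquad\text{in }L^1.
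\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:truncation} we may assume $0\le\ell\le K$. Theorem~\ref{th:cover} writes $S$ as a union of $J=e^{o(n)}$ non-empty sets $S_j=S\cap\Cell_{M_j}(\eps_n)$. McDiarmid's inequality gives
\[
\E\max_{j\le J}\Big|\min_{S_j}L-\E\min_{S_j}L\Big|\le CK\sqrt{\frac{\log(2J)}n}\longrightarrow0.
\]
Proposition~\ref{pr:local} holds uniformly in $j$, so
\begin{equation}\label{eq:finite}
\min_SL-\min_{j\le J}\E\min_{S_j}L_{M_j}\longrightarrow0\qquad\text{in }L^1.
\end{equation}
For any other center $M$ whose cell meets $S$, the same proposition gives, uniformly in $M$,
\[
\E\min_{S\cap\Cell_M(\eps_n)}L_M=\E\min_{S\cap\Cell_M(\eps_n)}L+o(1)\ge\E\min_SL+o(1).
\]
The infimum over all centers thus differs by $o(1)$ from the minimum over $j$ in \eqref{eq:finite}.
\end{proof}

By Lemma~\ref{lem:truncation}, \eqref{eq:finite} holds for unbounded losses too.

\begin{remark}[Positive temperature]
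For a bounded Lipschitz loss and any probability measure $\pi$ on $\B_R$, the same two proofs apply to the free energy
\[
-\frac1n\log\int e^{-\sum_i\ell(\Theta^Tx_i)}\,d\pi(\Theta),
\]
with integrals over cells in place of minima. One skips the discretization, takes $\beta=1$, and notes that summing over the cells costs at most $\frac1n\log J\to0$.
\end{remark}

\subsection{Illustration of the results}

In this subsection Assumptions~\ref{as:data} and~\ref{as:risk} hold, and the $x_i$ are copies of one vector $x$. The first consequence is that two data models have the same minimum as soon as each \emph{single} score has the same law in both.

\begin{corollary}\label{cor:invariance}
Let $x'$ satisfy the same hypotheses as $x$, with the same $\Sigma$, and let $L'$ be the corresponding risk. Suppose that the bounded Lipschitz distance between the laws of $\Theta^Tx$ and $\Theta^Tx'$ tends to $0$ uniformly on $S$. Then $\min_SL-\min_SL'\to0$ in $L^1$.
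\end{corollary}

\begin{proof}
We may assume $\ell$ bounded. Apply Theorem~\ref{th:cover} to the $2n$ vectors $x_i,x_i'$, so that \eqref{eq:finite} holds for both models with the same $S_j$ and $M_j$. Use \eqref{eq:cf} for $x$ and for $x'$ at a point of $S_j$. The Gaussian factor is the same and is bounded below, so $\varphi(M_jt)-\varphi'(M_jt)\to0$ for each $t$, uniformly in $j$. By tightness, $M_j^Tx$ and $M_j^Tx'$ can be coupled so that their difference tends to $0$ in probability. The two expected local minima then differ by $o(1)$.
\end{proof}

When $x'$ is Gaussian, this is a universality statement. In contrast with \cite{MS22}, nothing is required of linear combinations of points of $S$. The next example goes beyond universality and shows that the cells may disappear from the final formula.

\begin{example}[Spherical perceptron and projection pursuit]
Let $\Sigma=I_p$, $n=O(p)$ and $k=1$, and let $\ell$ be bounded and Lipschitz. Then
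\[
\min_{\|\theta\|=1}\avg\ell(\theta^Tx_i)
=\inf_{\|m\|\le1}\E\min_{\|v\|=1}\avg\ell\Big(m^Tx_i+\sqrt{1-\|m\|^2}\;v^Tg_i\Big)+o_{\PP}(1).
\]
Indeed, a unit vector $\theta\in\Cell_m(\eps_n)$ satisfies $\|\theta-m\|^2=1-\|m\|^2+O(\eps_n)$. Theorem~\ref{th:global} and \eqref{eq:l1} therefore give the lower bound. Conversely, for a given $m$, the minimizer $v$ on the right can be chosen uniformly distributed on the sphere, by rotation invariance. By Theorem~\ref{th:structure}, $N(v)+|m^Tv|\to0$ in probability. So with probability tending to one, $m+\sqrt{1-\|m\|^2}\,v$ lies in a cell with center $m$ and vanishing radius, within $o(1)$ of the sphere. Proposition~\ref{pr:local} and \eqref{eq:l1} give the upper bound.

The minimum thus depends on $x$ only through its one-dimensional marginals. The term $m=0$ is the Gaussian value, and the other terms account for every failure of universality in this problem, including \cite[Example~2]{MS22}.
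\end{example}

We turn to Gordon's inequality. Suppose that only the first column of $\Theta=(\theta,\Theta_0)$ varies in $S$, and write $y=\Theta_0^Tx$. For $\rho\ge0$ define
\[
\Risk(\theta,\rho)=\inf\big\{\E\,\ell(\theta^Tx+U,y):\ \E U^2\le\rho^2\big\},
\]
where $U$ may have any joint law with $x$. This is the population risk, under the true law of the data, after the most favorable perturbation of size $\rho$. For Gaussian data, a Lagrangian form of the following bound appears in \cite{ZKS22}.

\begin{theorem}[Gordon's inequality for concentrated data]\label{th:gordon}
Let $\xi\sim\mathcal N(0,\Sigma/n)$. Then
\[
\min_{S}L\ \ge\ \E\min_{\theta\in S}\big\{\Risk\big(\theta,(\xi^T\theta)_+\big)+r(\theta)\big\}-o_{\PP}(1).
\]
In particular, if $\Sigma=I_p$ and (U) holds, every non-empty closed subset $S$ of the unit sphere satisfies
\begin{equation}\label{eq:escape}
\min_{\theta\in S}\|X^T\theta\|\ge\sqrt n-\E\max_{\theta\in S}g^T\theta-o_{\PP}(\sqrt n),\qquad g\sim\mathcal N(0,I_p).
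\end{equation}
\end{theorem}

For matrices with independent entries, a bound of the form \eqref{eq:escape} is due to Oymak and Tropp \cite{OT18}.

\begin{proof}
The quantity $\Risk(\theta,\rho)$ depends only on $\rho$ and on the law $\nu_\theta$ of $(\theta^Tx,y)$. We define $\Risk(\nu,\rho)$ in the same way for any law $\nu$. Gluing couplings and rescaling $U$ shows that
\begin{equation}\label{eq:Rlip}
\big|\Risk(\nu,\rho)^{1/\gamma}-\Risk(\nu',\rho')^{1/\gamma}\big|\le C\big(W_\gamma(\nu,\nu')+|\rho-\rho'|\big).
\end{equation}
Let $S'$ be one of the sets $S_j$ in \eqref{eq:finite}. Its center has the form $M=(m,\Theta_0)$. Put
\[
A=\min_{\theta\in S'}\big\{\Risk(\theta,(\xi^T\theta)_+)+r(\theta)\big\}.
\]
Since $\Risk(\theta,\rho)=O(1)$, \eqref{eq:Rlip} shows that $A$ is an $O(1)$-Lipschitz function of $\xi$. Hence $A=\E A+o_{\PP}(1)$. By \eqref{eq:finite} and Proposition~\ref{pr:local}, it suffices to prove $\min_{S'}L_M\ge\E A-o_{\PP}(1)$.

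Condition on $X$. Write $v=\theta-m$ and $\sigma_v=\|\Sigma^{1/2}v\|$. Introduce a variable $w\in\B_{K'}$ standing for $G^Tv$, with the penalty $\max_{\|\alpha\|\le K}\alpha^T(G^Tv-w)$. Theorem~\ref{th:classical} replaces this penalty by $K(\|\sigma_vh-w\|-\sqrt n\,\xi^Tv)_+$, where $h\sim\mathcal N(0,I_n)$. Letting $K\to\infty$ and then $K'\to\infty$, we get $\PP(\min_{S'}L_M<t)\le2\PP(B\le t)$, where
\[
B=\inf\Big\{\avg\ell(m^Tx_i+\sigma_vh_i+u_i,y_i)+r(\theta):\ \theta\in S',\ \|u\|\le\sqrt n\,\xi^Tv\Big\}.
\]
Let $\hat\nu_\theta$ be the empirical law of the points $(m^Tx_i+\sigma_vh_i,y_i)$. Then
\[
B\ge\min_{\theta\in S'}\big\{\Risk(\hat\nu_\theta,(\xi^Tv)_+)+r(\theta)\big\}.
\]
All the laws involved have uniformly integrable moments of order $\gamma$. The law of large numbers in $W_\gamma$ for $(m^Tx_i,h_i,y_i)$, together with Lemma~\ref{lem:stein}, therefore gives $\sup_{S'}W_\gamma(\hat\nu_\theta,\nu_\theta)=o_{\PP}(1)$. Moreover $\xi^Tm=o_{\PP}(1)$. By \eqref{eq:Rlip}, $B\ge A-o_{\PP}(1)$, which proves the first claim.

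For \eqref{eq:escape}, take $\ell(s)=s^2$ and $r=0$. Then $\Risk(\theta,\rho)=(1-\rho)_+^2$, and $\max_S\xi^T\theta$ concentrates around its non-negative mean.
\end{proof}

\section{Trajectories of first-order methods}\label{sec:dynamics}

\subsection{Setup and notations}

We return to Assumption~\ref{as:data}, with possibly different laws. Fix $t_*\in\mathbb N$ and consider, for $0\le t\le t_*$, the iteration
\begin{equation}\label{eq:gfom}
\theta_t=F_t(z_0,\ldots,z_{t-1}),\qquad
z_t=\avg x_i\,f_t(x_i^T\theta_0,\ldots,x_i^T\theta_t),
\end{equation}
where $\theta_0=F_0$ is deterministic. Gradient descent on a smooth risk \eqref{eq:risk} has this form, the $k$ columns being processed in turn. So do its proximal and accelerated variants, and approximate message passing with deterministic Onsager coefficients.

\begin{assumption}[Algorithm]\label{as:algo}
The maps $F_t:(\R^p)^t\to\R^p$ are $O(1)$-Lipschitz, with $\|F_t(0)\|=O(1)$. The functions $f_t:\R^{t+1}\to\R$ are fixed and Lipschitz. Either they are bounded, or the $x_i$ satisfy (U) uniformly in $i$. For some constant $C$, $\PP(\|X\|>C\sqrt n)\to0$.
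\end{assumption}

No separability is required of $F_t$. The bound on $\|X\|$ makes the iteration stable. It holds for the first class of Example~\ref{ex:data} when $q\ge2$, by a net argument, and for isotropic log-concave data \cite{ALPT10}.

The \emph{Gaussian equivalent} of \eqref{eq:gfom} is defined recursively by
\begin{equation}\label{eq:equiv}
\begin{aligned}
\tilde\theta_t&=F_t(\tilde z_0,\ldots,\tilde z_{t-1}),&\mu_t&=\E\tilde\theta_t,\\
s_{i,t}&=x_i^T\mu_t+g_i^T(\tilde\theta_t-\mu_t),\qquad&\tilde u_{i,t}&=f_t(s_{i,0},\ldots,s_{i,t}),\\
\tilde z_t&=c_t+\avg g_i\tilde u_{i,t},&c_t&=\avg\E\big[(x_i-g_i)\tilde u_{i,t}\big].
\end{aligned}
\end{equation}
This is a first-order method driven by the Gaussian matrix $G$, the setting of Gaussian state evolution \cite{BMN20}. The data enter only through the deterministic drifts $c_t$ and the finitely many projections $x_i^T\mu_t$.

\begin{theorem}[Gaussian equivalence for algorithms]\label{th:dynamics}
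Under Assumptions~\ref{as:data} and~\ref{as:algo}, let $\psi:(\R^p)^{t_*+1}\to\R$ be $1$-Lipschitz, and let $\chi:\R^{t_*+1}\to\R$ be fixed, bounded and Lipschitz. Then
\begin{align*}
\psi(z_0,\ldots,z_{t_*})&=\E\,\psi(\tilde z_0,\ldots,\tilde z_{t_*})+o_{\PP}(1),\\
\avg\chi(x_i^T\theta_0,\ldots,x_i^T\theta_{t_*})&=\avg\E\,\chi(s_{i,0},\ldots,s_{i,t_*})+o_{\PP}(1).
\end{align*}
\end{theorem}

We prove the theorem for bounded $f_t$; Appendix~\ref{app:unbounded} removes this restriction. Set
\[
b_t=\E\tilde z_t=\avg\E[x_i\tilde u_{i,t}],\qquad\Omega=\{\|X\|\le C\sqrt n,\ \|G\|\le C\sqrt n\},
\]
with $C$ large enough that $\PP(\Omega)\to1$, and write $\E_\Omega=\E[\,\cdot\mid\Omega]$. An induction using \eqref{eq:bessel} shows that $\mu_t$, $b_t$ and $c_t$ have norm $O(1)$, and that
\begin{equation}\label{eq:apriori}
\|\tilde\theta_t\|+\|\tilde z_t\|+\frac{\|\tilde u_{\cdot,t}\|}{\sqrt n}
\le C\Big(1+\frac{\|G\|}{\sqrt n}\Big)^{2t+2}\Big(1+\sum_{j\le t}\frac{\|X^T\mu_j\|}{\sqrt n}\Big).
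\end{equation}
The right side is bounded in $L^2$. For the quantities attached to \eqref{eq:equiv} that we use, $\E$ and $\E_\Omega$ therefore differ by $o(1)$.

\begin{remark}\label{rem:lift}
The recursion \eqref{eq:equiv} is itself of the form \eqref{eq:gfom}, for the data $(x_i,g_i)\in\R^{2p}$ and the parameters $(\mu_t,\tilde\theta_t-\mu_t)$.
\end{remark}

\subsection{A trajectory as a near-minimizer}

The following deterministic lemma encodes a recursion in a single minimization problem, by giving much larger weights to the earlier steps.

\begin{lemma}\label{lem:encode}
Let $Z=(\zeta_0,\ldots,\zeta_{t-1})$ range over a compact set $\mathcal Z$. For $j<t$, let $P_j$ and $Q_j$ be $\Lambda$-Lipschitz functions of $(\zeta_0,\ldots,\zeta_{j-1})$, with values in $\R^p$ and $\R$. Suppose that the solution $\hat Z$ of the recursion $\hat\zeta_j=P_j(\hat Z)$ belongs to $\mathcal Z$. For $\eta\in(0,1)$, define $\lambda_t=1$, $\lambda_j=\lambda_{j+1}^2/\eta$ and
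\[
H=\sum_{j<t}\lambda_jh_j,\qquad h_j(Z)=\tfrac12\|\zeta_j-P_j(Z)\|^2+Q_j(Z).
\]
Then every $\Lambda$-Lipschitz function $Q$ satisfies
\[
\Big|\min_{\mathcal Z}(H+Q)-\min_{\mathcal Z}H-Q(\hat Z)\Big|\le C_{t,\Lambda}\,\eta.
\]
\end{lemma}

\begin{proof}
Let $e_j=\|\zeta_j-P_j(Z)\|$. By induction, $\|\zeta_j-\hat\zeta_j\|\le C\sum_{l\le j}e_l$. The weights decrease, and $Q_j$ involves only indices smaller than $j$. Hence
\[
(H+Q)(Z)-(H+Q)(\hat Z)\ge\sum_{j<t}\Big(\frac{\lambda_j}2e_j^2-C\lambda_{j+1}e_j\Big)
\ge-\frac{C^2}2\sum_{j<t}\frac{\lambda_{j+1}^2}{\lambda_j}=-\frac{C^2t}2\,\eta.
\]
So $\min(H+Q)$ is within $C\eta$ of $(H+Q)(\hat Z)$. Apply this also with $Q=0$ and subtract.
\end{proof}

To apply the lemma to \eqref{eq:gfom}, put $\theta_j(Z)=F_j(\zeta_0,\ldots,\zeta_{j-1})$ and
\[
u_{i,j}(Z)=f_j\big(x_i^T\theta_0(Z),\ldots,x_i^T\theta_j(Z)\big),\qquad
P_j=\avg x_iu_{i,j},\qquad Q_j=-\tfrac12\|P_j\|^2.
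\]
On $\Omega$, the functions $P_j$ and $Q_j$ are bounded and $O(1)$-Lipschitz. We have $\hat Z=(z_0,\ldots,z_{t-1})$ and
\begin{equation}\label{eq:hj}
h_j(Z)=\tfrac12\|\zeta_j\|^2-\avg(x_i^T\zeta_j)\,u_{i,j}(Z).
\end{equation}
Let $\mathcal Z$ be a ball of constant radius that contains, on $\Omega$, both $\hat Z$ and $\tilde Z=(\tilde z_0,\ldots,\tilde z_{t-1})$.

For $t'\in\{t-1,t\}$, an \emph{observable of depth $t'$} is a function
\[
Q(Z)=\psi(Z)+\avg\chi\big(x_i^Tw,x_i^T\theta_0(Z),\ldots,x_i^T\theta_{t'}(Z)\big),
\]
where $\psi$ is $O(1)$-Lipschitz, $\chi$ is fixed, bounded and Lipschitz, and $w\in\B_1$ is deterministic. It is $O(1)$-Lipschitz on $\Omega$. By \eqref{eq:hj}, $H+Q$ is an empirical risk \eqref{eq:risk} in the parameter
\[
\Theta(Z)=\big(\zeta_0,\ldots,\zeta_{t-1},\theta_0(Z),\ldots,\theta_{t'}(Z),w\big),
\]
which is constrained to the set $S=\Theta(\mathcal Z)$. This is where we need arbitrary constraint sets.

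Let $H_K$ be obtained by replacing $x_i^T\zeta_j$ with $[x_i^T\zeta_j]_K$ in \eqref{eq:hj}. The loss of $H_K+Q$ is then fixed, bounded and Lipschitz, and it is non-negative after adding a constant. Since $|s-[s]_K|\le s^2/K$, we have $\sup_{\mathcal Z}|H-H_K|\le C_\eta/K$ on $\Omega$. For $K=K(\eta)$ large enough, Lemma~\ref{lem:encode} gives, on $\Omega$ and for every compact $\mathcal Z'\subset\mathcal Z$ containing $\hat Z$,
\begin{equation}\label{eq:encode}
\Big|\min_{\mathcal Z'}(H_K+Q)-\min_{\mathcal Z'}H_K-Q(\hat Z)\Big|\le C\eta.
\end{equation}

\begin{proposition}[A trajectory stays in one cell]\label{pr:onecell}
For any family of $e^{o(n)}$ observables with a common $\chi$,
\[
\max_Q|Q(\hat Z)-\E_\Omega Q(\hat Z)|=o_{\PP}(1).
\]
If $M$ is deterministic and $\|M-\E_\Omega\Theta(\hat Z)\|_F\to0$, then $d_M(\Theta(\hat Z))=o_{\PP}(1)$. The same statements hold for $\tilde Z$, with the scores $s_{i,j}$ in place of $x_i^T\theta_j$.
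\end{proposition}

\begin{proof}
Take $\mathcal Z'=\mathcal Z$ in \eqref{eq:encode}. The difference of the two minima changes by at most $C_\eta/n$ when one sample is changed. By McDiarmid's inequality and a union bound, with probability tending to one every $Q(\hat Z)$ is within $C\eta$ of a deterministic number. Since $Q(\hat Z)$ has bounded oscillation on $\Omega$, this number is within $C\eta+o(1)$ of $\E_\Omega Q(\hat Z)$. As $\eta$ is arbitrary, the first claim follows.

Apply it to the scalar products of the columns of $\Theta(Z)$ with the vectors $\Sigma_im_b$ and with the vectors of the sets $\mathcal W_i$ of Theorem~\ref{th:structure}, for all $i\le n$. There are $e^{o(n)}$ of these. We obtain $d_M(\Theta(\hat Z))\le C\eps+o_{\PP}(1)$ for every fixed $\eps>0$.

The first claim used only independence and the bound on the operator norm. By Remark~\ref{rem:lift} it holds for $\tilde Z$, and the second claim follows for $\tilde Z$ in the same way.
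\end{proof}

\subsection{Comparison of the two trajectories}

\begin{proposition}\label{pr:compare}
Let $M=(b_0,\ldots,b_{t-1},\mu_0,\ldots,\mu_{t'},w)$ and suppose that $\|M-\E_\Omega\Theta(\hat Z)\|_F\to0$. Then every observable of depth $t'$ satisfies
\[
Q(\hat Z)=\psi(\tilde Z)+\avg\chi(x_i^Tw,s_{i,0},\ldots,s_{i,t'})+o_{\PP}(1).
\]
\end{proposition}

\begin{proof}
Note that $M=\E\Theta(\tilde Z)$. By Proposition~\ref{pr:onecell}, there is a sequence $\eps\to0$ such that, with probability tending to one, both $\hat Z$ and $\tilde Z$ belong to the deterministic set
\[
\mathcal Z'=\big\{Z\in\mathcal Z:\ d_M(\Theta(Z))\le\eps,\ \ |c_j^T(\zeta_j-b_j)|\le\eps\ \text{ for all }j<t\big\}.
\]
Fix $\eta$ and $K$. Proposition~\ref{pr:local}, applied on $\Theta(\mathcal Z')$, replaces the two minima in \eqref{eq:encode} by those of the local Gaussian risks with center $M$, up to $o_{\PP}(1)$.

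Let us identify these risks. The score $x_i^T\theta_j(Z)$ becomes $x_i^T\mu_j+g_i^T(\theta_j(Z)-\mu_j)$, and $x_i^Tw$ is unchanged. Let $\tilde u_{i,j}(Z)$ and $\tilde Q(Z)$ be the resulting versions of $u_{i,j}(Z)$ and $Q(Z)$. As before, the clipping can be removed on $\Omega$ at a cost $C_\eta/K$. The function $h_j$ then becomes
\[
\tfrac12\|\zeta_j\|^2-\avg\big(x_i^Tb_j+g_i^T(\zeta_j-b_j)\big)\tilde u_{i,j}(Z)
=\tfrac12\|\zeta_j-\tilde P_j(Z)\|^2+\tilde Q_j(Z)+c_j^T(\zeta_j-b_j),
\]
where
\[
\tilde P_j=c_j+\avg g_i\tilde u_{i,j},\qquad
\tilde Q_j=c_j^Tb_j-\tfrac12\|\tilde P_j\|^2-\avg(x_i-g_i)^Tb_j\,\tilde u_{i,j}.
\]
On $\Omega$, these are $O(1)$-Lipschitz functions of $(\zeta_0,\ldots,\zeta_{j-1})$. The term $c_j^T(\zeta_j-b_j)$ is at most $\eps$ in absolute value on $\mathcal Z'$. The solution of $\zeta_j=\tilde P_j(Z)$ is exactly $\tilde Z$.

By Lemma~\ref{lem:encode}, the difference of the two local minima is within $C\eta+C_\eta/K+o_{\PP}(1)$ of $\tilde Q(\tilde Z)$. Compare with \eqref{eq:encode}, choosing $\eta$ small and then $K$ large.
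\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:dynamics} for bounded $f_t$]
We show by induction on $t$ that
\begin{equation}\label{eq:induction}
\|\E_\Omega\theta_j-\mu_j\|+\|\E_\Omega z_j-b_j\|\longrightarrow0\qquad\text{for all }j<t.
\end{equation}
There is nothing to prove for $t=0$. Assume \eqref{eq:induction} for some $t\le t_*$.

Proposition~\ref{pr:compare} applies at depth $t-1$. With $\psi=w^TF_t$ and $\chi=0$, it gives $w^T(\theta_t-\tilde\theta_t)=o_{\PP}(1)$. This variable is bounded on $\Omega$, so $w^T(\E_\Omega\theta_t-\mu_t)\to0$. Since $w\in\B_1$ is an arbitrary sequence, $\|\E_\Omega\theta_t-\mu_t\|\to0$.

The proposition now applies at depth $t$. Take $\psi=0$ and $\chi(\alpha,s)=[\alpha]_Kf_t(s)$. The clipping costs at most $C/K$ on $\Omega$, so letting $K\to\infty$ gives
\[
w^Tz_t-\avg(w^Tx_i)\,\tilde u_{i,t}=o_{\PP}(1).
\]
Taking expectations as above, $\|\E_\Omega z_t-b_t\|\to0$. This proves \eqref{eq:induction} for $t+1$.

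Finally, apply Proposition~\ref{pr:compare} with $t=t_*+1$ and $t'=t_*$. By Proposition~\ref{pr:onecell} and \eqref{eq:apriori}, its right side is within $o_{\PP}(1)$ of the expectation in the theorem.
\end{proof}

\subsection{Necessity of quadratic concentration}

\begin{proposition}\label{pr:necessity}
Let the $x_i$ be independent copies of $x$, with $\|\Sigma\|=O(1)$. Suppose that the conclusion of Theorem~\ref{th:dynamics} holds with $t_*=0$, whatever label $y\in\{-1,0,1\}$ is appended to $x$. Then $x$ is quadratically concentrated.
\end{proposition}

\begin{proof}
Let $0\le A\le I_p$, $\Delta=\tr(A\Sigma)-x^TAx$ and $q=\PP(\Delta>0)$. Let $y$ be an independent uniform sign times the indicator of $\{\Delta>0\}$. Choose $\theta_0$ and $f_0$ so that $f_0$ returns the label. The first $p$ coordinates of $z_0$ and $\tilde z_0$ are then $z=\frac1n\sum_iy_ix_i$ and $\tilde z=\frac1n\sum_iy_ig_i$. Direct computation gives
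\[
\E\|A^{1/2}\tilde z\|=\Big(\frac{q\tr(A\Sigma)}n\Big)^{1/2}+o(1),\qquad
\E\|A^{1/2}z\|^2=\frac{q\tr(A\Sigma)-\E\Delta_+}n.
\]
By hypothesis, $\|A^{1/2}z\|^2=q\tr(A\Sigma)/n+o_{\PP}(1)$. Fatou's lemma forces $\E\Delta_+=o(n)$, and $\E|\Delta|=2\E\Delta_+$.
\end{proof}

\appendix

\section{Side results on truncation}

\subsection{Proof of Lemma~\ref{lem:truncation}}\label{app:loss}

We truncate the loss one sample at a time. Let $h$ be the loss of sample $i$, as a function of $\Theta$. Let $H$ be the sum of $nr$ and of the current losses of the other samples. Choose a minimizer $\Theta_*$ of $H$ on $S'$ that is independent of $(x_i,g_i)$. We have
\[
\min_{S'}\big(H+\min(h,K)\big)=\min\Big(\min_{S'}(H+h),\ \min_{S'}H+K\Big),
\qquad\min_{S'}(H+h)\le\min_{S'}H+h(\Theta_*).
\]
Truncating $h$ thus lowers the minimum by at most $(h(\Theta_*)-K)_+$. By independence, this has expectation at most $\sup_{\Theta\in\B_R}\E(h(\Theta)-K)_+$. This supremum tends to $0$ uniformly as $K\to\infty$, because $\ell(s)\le C(1+\|s\|^\gamma)$ and the $\gamma$-th powers of the scores are uniformly integrable. Sum over $i$ and divide by $n$.\qed

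\subsection{Theorem~\ref{th:dynamics} for unbounded non-linearities}\label{app:unbounded}

Assume (U). On $\Omega$, the iterates of \eqref{eq:gfom} have norm $O(1)$, and each step is an $O(1)$-Lipschitz function of the previous iterates. Write $u_{i,t}=f_t(x_i^T\theta_0,\ldots,x_i^T\theta_t)$. Let $\theta_t^{(i)}$ be the iterates obtained when $x_i$ is replaced by $0$; on $\Omega$ they also have norm $O(1)$.

The two recursions differ by the source terms $x_iu_{i,j}/n$, of norm at most $C|u_{i,j}|/\sqrt n$. Hence, on $\Omega$,
\[
|x_i^T\theta_t|\le|x_i^T\theta^{(i)}_t|+C\sum_{j<t}|u_{i,j}|,
\qquad\text{and by induction}\qquad
|u_{i,t}|\le C\Big(1+\sum_{j\le t}|x_i^T\theta_j^{(i)}|\Big).
\]
Since $\theta_j^{(i)}$ is independent of $x_i$, condition (U) shows that the variables $u_{i,t}^2\mathbf 1_\Omega$ are uniformly integrable. Thus there is a function $\omega(K)\to0$, independent of $n$, such that
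\[
\E_\Omega\,\avg\big(u_{i,t}-[u_{i,t}]_K\big)^2\le\omega(K)^2 .
\]
By the Lipschitz property, replacing every $f_t$ by $[f_t]_K$ moves the iterates and the normalized score vectors $X^T\theta_t/\sqrt n$ by at most $C\omega(K)$ in $L^2(\Omega)$.

By Remark~\ref{rem:lift}, the last display also holds for the $\tilde u_{i,t}$. In \eqref{eq:equiv}, clipping also changes the deterministic parameters. Writing $\Delta$ for the change of a quantity, we have, by \eqref{eq:bessel},
\[
\|\Delta\mu_t\|\le\E\|\Delta\tilde\theta_t\|,\qquad
\|\Delta c_t\|\le C\big(\E\|\Delta\tilde u_{\cdot,t}\|^2/n\big)^{1/2}.
\]
The complement of $\Omega$ contributes $o(1)$ to these expectations, since under (U) the square of the right side of \eqref{eq:apriori} is uniformly integrable. By induction on $t$, the iterates and normalized scores of \eqref{eq:equiv} move by at most $C\omega(K)+o(1)$ in $L^2$. Apply the theorem to the bounded functions $[f_t]_K$ and let $K\to\infty$.\qed

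\end{document}
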